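\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\G{{\Gamma}}
\def\cG{{\mathcal G}}
\def\U{{\mathcal U}}
\def\M{{\mathcal M}}
\def\Mbar{{\overline{\M}}}
\def\Ybar{{\overline{Y}}}
\def\Zbar{{\overline{Z}}}
\def\Sp{{\mathrm{Sp}}}
\def\GL{{\mathrm{GL}}}
\def\un{{\mathrm{un}}}
\def\alg{{\mathrm{alg}}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\End{\operatorname{End}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\begin{document}

\title[Weight Filtrations and Superrigidity]{Relative Weight Filtrations and
a Superrigidity Theorem for Mapping Class Groups}
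\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Suppose that $S$ is a closed oriented surface of genus $g\ge 3$. The relative
completion of its mapping class group $\G_S$ is a proalgebraic group
$$
1 \to \U_S \to \cG_S \to \Sp(H_1(S)) \to 1
$$
whose kernel $\U_S$ is prounipotent. Its representations are well understood,
thanks to the work of Hain \cite{hain:torelli}. Those of $\G_S$ are not. They
include the Prym representations and the quantum representations, and no
classification is in sight. The purpose of this paper is to determine which
representations of $\G_S$ come from $\cG_S$. The answer is that this is
decided by two Dehn twists.

Choose a sphere with four holes $L$ in $S$ whose complement is connected, and
simple closed curves $x$ and $y$ in $L$ with intersection number two. Our main
result, Theorem~\ref{thm:main}, is the following.

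\begin{quote}
{\em A finite dimensional complex representation of $\G_S$ extends to $\cG_S$
if and only if the Dehn twists about $x$ and $y$ generate a unipotent group.
In that case the Torelli group acts unipotently, and every composition factor
is an algebraic representation of the symplectic group.}
\end{quote}

The theorem holds in each genus $g\ge 3$. Nothing is assumed about the
dimension of the representation or the size of the Jordan blocks of a Dehn
twist, and the representation need not be semi-simple, rigid, or of Hodge
theoretic origin. In geometric terms, whether a local system on the moduli
space $\M_g$ is built from the homology of the universal curve can be read off
from its degeneration along one copy of $\M_{0,4}$ in the boundary.

One consequence is a converse of a theorem of Hain \cite{hain:rwf}. He showed
that the relative weight filtration of $\cG_S$ associated to a pants
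decomposition depends only on the corresponding handlebody. In
Section~\ref{sec:applications} we show that $\cG_S$ accounts for all
representations that carry such a filtration. For semi-simple representations
with unipotent Dehn twists, invariance under a single $A$-move is enough. We
also obtain a description of $\cG_S$ that makes no reference to the symplectic
group. And we show that a polarized variation of Hodge structure over $\M_g$
with unipotent monodromy comes from the symplectic group as soon as its limit
at one irreducible rational nodal curve is Hodge--Tate.

Most earlier rigidity theorems for linear representations of $\G_S$ bound the
dimension in terms of the genus. This is so in the work of Franks and Handel
\cite{franks-handel}, Korkmaz \cite{korkmaz}, and Kaufmann, Salter, Zhang and
Zhong \cite{kszz}; see also \cite{dimensions}. The closest result without such
a bound is due to Brevidelli \cite{brevidelli}. He proves that the Torelli
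group of $S$ acts trivially if $(\tau_a-1)(\tau_b-1)$ acts as zero for all
Dehn twists about disjoint or equal non-separating curves. Representations in
which $(\tau_a-1)^2=0$ are studied by Morris \cite{morris} in connection with
families of abelian varieties. In finite dimensions each of these conditions
implies our hypothesis (Remark~\ref{rem:scott}), but both confine the Jordan
blocks to size two. We have not been able to decide whether the unipotence of
{\em one} Dehn twist already implies our hypothesis.

The tool is the relative weight filtration. Theorems of Mochizuki
\cite{mochizuki:nilp,mochizuki:tame} imply that it is available in every
semi-simple representation. In Section~\ref{sec:weight} we extract from them a
criterion for two commuting Dehn twists to have the same weight filtration.
This is used to spread unipotence from $L$ to all subsurfaces of genus zero in
Section~\ref{sec:planar}, and from these to surface braid groups in
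Section~\ref{sec:braid}. A group theoretic argument in
Section~\ref{sec:torelli} then reaches the Torelli group. The plan of
attaching subspaces to curves and comparing them along a connected graph of
curves comes from \cite{franks-handel,korkmaz}. There the subspaces are
eigenspaces, and the comparison depends on the dimension being small.

\begin{convention}
Representations are finite dimensional and complex, and completions are taken
over $\C$. Surfaces are compact, connected and oriented. A {\em subsurface} has
negative Euler characteristic, and none of its boundary components bounds a
disk in the ambient surface. A {\em curve} is a simple closed curve that
neither bounds a disk nor is parallel to the boundary. The Dehn twist about $c$
is denoted by $\tau_c$. Standard facts about mapping class groups can be found
in \cite{primer}.
\end{convention}

\section{Mapping Class Groups and Unipotent Actions}

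\subsection{Unipotent Actions}

A group {\em acts unipotently} on a vector space $V$ if all of its composition
factors on $V$ are trivial. We shall use three elementary facts.
\begin{enumerate}
\item A normal subgroup of $\Delta$ that acts unipotently on a $\Delta$-module
acts trivially on each of its semi-simple subquotients. This follows from
Clifford's theorem that the restriction of a semi-simple module to a normal
subgroup is semi-simple.
\item If $K$ and $K'$ act unipotently and $K'$ normalizes $K$, then $KK'$ acts
unipotently. This follows from (1).
\item A virtually solvable linear group that is generated by unipotent elements
acts unipotently. Indeed, its Zariski closure is connected, so that the
Lie--Kolchin Theorem applies.
\end{enumerate}

\subsection{Mapping Class Groups}

Suppose that $Y$ is a surface of genus $h$ with $n\ge 0$ boundary components
and that $\chi(Y)<0$. Denote its mapping class group, relative to the boundary,
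by $\G_Y$. The twists about the boundary components are central. The quotient
$\G_Y'$ of $\G_Y$ by them is the pure mapping class group of a surface with $n$
marked points, which is the orbifold fundamental group of $\M_{h,n}$. If the
boundary twists act unipotently on a $\G_Y$-module, then its composition
factors are $\G_Y'$-modules.

Let $\Ybar$ be the closed surface obtained by capping the boundary of $Y$ with
disks. Set
$$
B_Y = \ker\{\G_Y \to \G_{\Ybar}\} \text{ and }
T_Y = \ker\{\G_Y \to \Sp(H_1(\Ybar))\}.
$$
When $n\le 1$, $T_Y$ is the usual Torelli group.

A {\em lantern} is a subsurface that is a sphere with four holes. The group
$\G_L$ of a lantern is generated by the boundary twists and the twists about
any two curves in $L$ with intersection number two. Given a representation of
$\G_Y$, we say that a subsurface $Z$ of $Y$ is {\em unipotent} if $\G_Z$ acts
unipotently.

\subsection{Representations of the Relative Completion}

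Suppose that $h\ge 3$. Denote by $\cG_Y$ the completion of $\G_Y$ relative to
$\G_Y\to\Sp(H_1(\Ybar))$. It is universal among the extensions of
$\Sp(H_1(\Ybar))$ by a prounipotent group to which this homomorphism lifts
\cite[\S3]{hain:rwf}.

\begin{proposition}
\label{prop:extend}
A representation $\rho:\G_Y\to\GL(V)$ extends to $\cG_Y$ if and only if $T_Y$
acts unipotently and the twists about non-separating curves are unipotent. In
this case, its composition factors are algebraic representations of
$\Sp(H_1(\Ybar))$ and every subsurface of genus $0$ is unipotent.
\end{proposition}

\begin{proof}
A subgroup of $\G_Y$ whose image in $\Sp(H_1(\Ybar))$ is unipotent maps into a
prounipotent subgroup of $\cG_Y$. This applies to $T_Y$ and to Dehn twists. It
also applies to $\G_Z$ when $Z$ has genus $0$, since $\G_Z$ is generated by
twists about curves whose classes span an isotropic subspace.

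Conversely, suppose that $\rho$ satisfies the two conditions. Each composition
factor $\sigma$ is a representation of $\Sp(H_1(\Ybar;\Z))$. By superrigidity
\cite{bms,margulis}, it agrees with an algebraic representation $\alpha$ on a
subgroup of finite index. If $t$ is the image of a non-separating twist, then
$\sigma(t)$ and $\alpha(t)$ are unipotent and have the same $m$th power for
some $m\ge 1$. So they are equal. Since such $t$ generate, $\sigma=\alpha$. It
follows that the Zariski closure of the image of $\G_Y$ in
$\GL(V)\times\Sp(H_1(\Ybar))$ is an extension of $\Sp(H_1(\Ybar))$ by a
unipotent group. The universal property gives the extension of $\rho$.
\end{proof}

\section{Weight Filtrations of Dehn Twists}
\label{sec:weight}

Denote the weight filtration of a nilpotent endomorphism $N$ by $W(N)_\bullet$.
It is centered at $0$, and $N$ lowers it by $2$. (Cf.\ \cite[\S7]{hain:rwf}.)
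The following theorem is the only deep result from algebraic geometry that is
needed to prove Theorem~\ref{thm:main}.

\begin{theorem}[Mochizuki]
\label{thm:mochizuki}
Suppose that $D$ is a divisor with normal crossings in a smooth
quasi-projective variety $X$, and that $E$ is a semi-simple complex local
system on $X-D$ whose local monodromy about $D$ is unipotent.
\begin{enumerate}
\item[(a)] If $D$ is smooth and is the divisor of a regular function $f$, and
if $N$ is the logarithm of the local monodromy, then the graded nearby cycles
$\Gr^{W(N)}_\bullet\psi_f E$ form a semi-simple local system on $D$.
\item[(b)] If $N_1$ and $N_2$ are the logarithms of the monodromy about two
branches of $D$ through a point, then $W(N_1+N_2)_\bullet$ induces on each
$\Gr_k^{W(N_1)}$ the weight filtration of $N_2$, reindexed so that it is
centered at $k$.
\end{enumerate}
\end{theorem}

Assertion (a) is a case of the third part of Kashiwara's conjecture, which is
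stated in \cite[\S1.2]{drinfeld} and proved in \cite{mochizuki:tame}. See also
\cite[\S9.3]{bbt}. Assertion (b) identifies $W(N_1+N_2)_\bullet$ as a relative
weight filtration. It is proved in \cite[Thm.~1.2]{mochizuki:nilp} for tame
nilpotent harmonic bundles with trivial parabolic structure. It applies to $E$
because a semi-simple local system has a tame pure imaginary pluriharmonic
metric \cite{jost-zuo,mochizuki:tame}, and this is nilpotent with trivial
parabolic structure along the divisors about which the monodromy is unipotent.
For variations of Hodge structure, (b) is due to Cattani and Kaplan
\cite{cattani-kaplan}.

For a curve $x$ in $Y$, denote by $\G_Y(x)$ the subgroup of $\G_Y$ of classes
with a representative supported away from $x$. It has finite index in the
stabilizer of $x$. When $\tau_x$ acts unipotently on $E$, denote its logarithm
by $N_x$ and set $W^x_\bullet=W(N_x)_\bullet$. This filtration of $E$ is
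preserved by $\G_Y(x)$, and $\tau_x$ acts trivially on its graded quotients.
If $\phi\in\G_Y$, then $\phi W^x_\bullet=W^{\phi(x)}_\bullet$.

\begin{definition}
Suppose that $E$ is a $\G_Y$-module and that $x$ and $y$ are disjoint curves.
We say that $y$ is {\em subordinate} to $x$ if $\tau_y$ lies in a normal
subgroup of $\G_Y(x)$ that acts unipotently on $E$.
\end{definition}

\begin{proposition}
\label{prop:compare}
Suppose that $E$ is a semi-simple $\G_Y'$-module. If each of the disjoint
curves $x$ and $y$ is subordinate to the other, then
$W^x_\bullet=W^y_\bullet$.
\end{proposition}

\begin{proof}
Both twists are unipotent. We may assume that $x$ and $y$ are not isotopic.
View $E$ as a local system on $\M_{h,n}$. Suppose that $X\to\Mbar_{h,n}$ is an
\'etale map from a connected smooth affine variety to the stack of stable
curves. Denote the inverse image of the boundary by $D$. Since the map is
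dominant, the image of $\pi_1(X-D)$ in $\G_Y'$ has finite index. In
characteristic zero, semi-simplicity is unaffected by passing to or from a
subgroup of finite index. So the pullback of $E$ to $X-D$ is semi-simple. Its
monodromy about a branch of $D$ is the twist about the vanishing cycle.

First take $X$ to be a neighbourhood of a curve with one node whose vanishing
cycle is $x$. Shrink it so that $D$ is smooth, connected and principal. Since
$D$ dominates the corresponding boundary stratum, the fundamental group of its
punctured normal bundle maps onto a subgroup of finite index of the stabilizer
of $x$ in $\G'_Y$. Theorem~\ref{thm:mochizuki}(a) therefore implies that
$\Gr^{W^x}_\bullet E$ is a semi-simple $\G_Y(x)$-module. Since $y$ is
subordinate to $x$, $N_y$ acts on it as zero.

Now take $X$ to be a small neighbourhood of a curve with two nodes whose
vanishing cycles are $x$ and $y$. By Theorem~\ref{thm:mochizuki}(b), the
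filtration that $W(N_x+N_y)_\bullet$ induces on $\Gr_k^{W^x}E$ has its only
jump at $k$. As this holds for all $k$, we have
$W(N_x+N_y)_\bullet=W^x_\bullet$. The same argument applies with $x$ and $y$
exchanged.
\end{proof}

\begin{lemma}
\label{lem:commute}
Suppose that $E$ is a semi-simple $\G_Y$-module on which $\tau_x$ is unipotent.
If a normal subgroup $K$ of $\G_Y$ preserves $W^x_\bullet$, then its action on
$E$ commutes with that of $\tau_x$.
\end{lemma}

\begin{proof}
The elements of $K$ that act trivially on $\Gr^{W^x}_\bullet E$ form a normal
subgroup of $K$ that acts unipotently on $E$. It acts trivially, as $E$ is a
semi-simple $K$-module. It contains the commutator of $\tau_x$ with each
element of $K$.
\end{proof}

\section{Subsurfaces of Genus Zero}
\label{sec:planar}

A sphere with five holes contains ten types of lanterns. Six of them suffice to
control it.

\begin{lemma}
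\label{lem:hexagon}
Suppose that $P$ is a sphere with five holes, labelled $a,b,1,2,3$, and that
$V$ is a $\G_P$-module. Call a curve $x$ {\em mixed} if it bounds a pair of
pants with one lettered and one numbered hole, and denote the lantern on its
other side by $P_x$. If $P_x$ is unipotent for every mixed curve $x$, then $P$
is unipotent.
\end{lemma}

\begin{proof}
Each boundary twist of $P$ lies in one of the groups $\G_{P_x}$, and is
therefore unipotent. Consequently $\G_P(x)$ acts unipotently whenever $x$ is
mixed. Let $E$ be a composition factor of $V$. It is a $\G_P'$-module.

Replace the holes by marked points and arrange them as the vertices of a
triangular bipyramid with apexes $a$ and $b$. For each edge $ij$, let $x_{ij}$
be the boundary of a small neighbourhood of it and let $\tau_{ij}$ be the
corresponding twist. Consecutive members of the sequence
$$
x_{a1},\ x_{b2},\ x_{a3},\ x_{b1},\ x_{a2},\ x_{b3}
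$$
are disjoint and mixed, and so are subordinate to each other. By
Proposition~\ref{prop:compare}, the six curves determine the same filtration of
$E$. All six twists act trivially on its graded quotients. Thus the subgroup
$K$ of $\G_P'$ that they generate acts unipotently on $E$.

It remains to see that $K=\G_P'$. The lantern relation of the face $b23$
expresses $\tau_{a1}$ as the product of $\tau_{b2}$, $\tau_{b3}$ and
$\tau_{23}$ in some order. So $\tau_{23}\in K$. Similarly $\tau_{12}\in K$.
Hence $K$ contains the twists of the five sides of the imbedded pentagon
$a,1,2,b,3$. The lantern relations of triples of consecutive vertices show that
it also contains the twists of the five diagonals in either of the disks that
the pentagon bounds. These ten twists are the images of Artin's generators of
the pure braid group, so they generate $\G_P'$.
\end{proof}

\begin{proposition}
\label{prop:lanterns}
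Suppose that $S$ is closed of genus $g\ge 3$ and that $V$ is a $\G_S$-module.
If one lantern in $S$ with connected complement is unipotent, then all lanterns
in $S$ are unipotent.
\end{proposition}

\begin{proof}
We use induction on the number $k$ of components of the complement of the
lantern $L$. The lanterns with $k=1$ form a single $\G_S$-orbit, so this case
is the hypothesis.

Suppose that $k\ge 2$. Then some complementary component $Z$ has positive genus
and at most two boundary circles. Indeed, a component with only one boundary
circle has positive genus. If there is no such component, then there are two
components, each with two boundary circles, and their genera add up to
$g-2>0$.

Since $Z$ has positive genus, it contains a pair of pants that has one boundary
circle in $\partial Z$ and whose complement $Z'$ in $Z$ is connected. The union
of this pair of pants with $L$ is a subsurface $P$ of genus $0$ with five
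holes. Its complement again has $k$ components. The boundary circles of $Z'$
and the other boundary circles of $P$ form two sets, one with two elements and
one with three. Label them by letters and numbers accordingly.

If $x$ is mixed, then the pair of pants that it cuts off from $P$ joins $Z'$ to
a different component of $S-P$. So the complement of $P_x$ has $k-1$
components, and $P_x$ is unipotent. Lemma~\ref{lem:hexagon} implies that $P$,
and therefore $L$, is unipotent.
\end{proof}

\begin{proposition}
\label{prop:planar}
Suppose that $Y$ is a sphere with $n\ge 4$ holes and that $V$ is a
$\G_Y$-module. If all lanterns in $Y$ are unipotent, then $Y$ is unipotent.
\end{proposition}

\begin{proof}
We use induction on $n$, and may assume that $n\ge 5$. Each Dehn twist,
including each boundary twist, lies in the group of a lantern. So all pairs of
pants are unipotent. A curve $x$ cuts $Y$ into two spheres with fewer than $n$
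holes. Both are unipotent and their groups commute. Thus $\G_Y(x)$ acts
unipotently, and any two disjoint curves are subordinate to each other.

The curve complex of $Y$ is connected as $n\ge 5$. By
Proposition~\ref{prop:compare}, the filtration $W^x_\bullet$ of a composition
factor $E$ of $V$ does not depend on $x$. All Dehn twists act trivially on its
graded quotients. Since they generate $\G_Y$, $E$ is trivial.
\end{proof}

\section{Surface Braid Groups}
\label{sec:braid}

In positive genus, $\G_Y$ will not act unipotently. The subgroup $B_Y$, which
is a central extension of a surface braid group when $h\ge 2$, takes its place.

\begin{proposition}
\label{prop:braid}
Suppose that $\chi(Y)\le -2$ and that $V$ is a $\G_Y$-module. If all lanterns
in $Y$ are unipotent, then $B_Y$ acts unipotently.
\end{proposition}

\begin{proof}
We may assume that $Y$ has boundary. The proof is by induction on the genus $h$
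of $Y$. The case $h=0$ is Proposition~\ref{prop:planar}. Suppose that $h\ge 1$.
Boundary twists and twists about non-separating curves lie in groups of
lanterns, and so are unipotent. Let $E$ be a composition factor of $V$. It is a
$\G'_Y$-module, and we have to show that $B_Y$ acts trivially on it.

Denote by $Y_d$ the surface obtained by cutting $Y$ along a non-separating
curve $d$. It has genus $h-1$ and the same Euler characteristic as $Y$. By
induction, $B_{Y_d}$ acts unipotently. Its image is a normal subgroup of
$\G_Y(d)$.

Call two non-separating curves $d$ and $d'$ {\em adjacent} if they are disjoint
and bound a pair of pants with a component of $\partial Y$. In this case $d'$
bounds a disk when the boundary of $Y_d$ is capped, so that
$\tau_{d'}\in B_{Y_d}$. Adjacent curves are thus subordinate to each other.
By Proposition~\ref{prop:compare}, they determine the same filtration of $E$.

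If $\phi\in B_Y$, then $d$ and $\phi(d)$ are isotopic in $\Ybar$. Regard the
holes as marked points. A generic isotopy crosses them one at a time, and the
curves just before and just after a crossing are, up to isotopy, adjacent.
Consequently
$$
\phi W^d_\bullet = W^{\phi(d)}_\bullet = W^d_\bullet.
$$
Lemma~\ref{lem:commute} now implies that the action of $B_Y$ on $E$ commutes
with the twists about all non-separating curves. These generate $\G'_Y$ as
$h\ge 1$. So $B_Y$ acts on $E$ by scalars.

The fundamental group of a surface of positive genus, with or without
punctures, is generated by non-separating simple loops. Pushing a marked point
around such a loop gives a class $\tau_d\tau_{d'}^{-1}$, where $d$ and $d'$ are
adjacent. Repeated use of the Birman exact sequence shows that these classes
generate the image of $B_Y$ in $\G'_Y$. Each is unipotent, being a product of
commuting unipotent operators. The scalars are therefore all $1$.
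\end{proof}

\section{Torelli Groups and the Main Theorem}
\label{sec:torelli}

Throughout this section $S$ is closed of genus $g\ge 3$. Suppose that $d$ and
$e$ are curves that meet transversely in one point. The complement $Z$ of an
open regular neighbourhood of $d\cup e$ has genus $g-1$ and one boundary
component. It lies in the surface $S_d$ obtained by cutting $S$ along $d$, and
capping $S_d$ gives $\Zbar$. Set $B=B_{S_d}$. Since $\G_Z\to\G_{\Zbar}$ is
surjective,
\begin{equation}
\label{eqn:product}
\G_{S_d}=B\,\G_Z \text{ and } T_{S_d}=B\,T_Z.
\end{equation}

\begin{lemma}
\label{lem:generate}
The group $\G_S$ is generated by $\tau_e$ and the image of $B$.
\end{lemma}

\begin{proof}
Denote the subgroup that they generate by $K$. Since $\G_Z$ normalizes $B$ and
commutes with $\tau_e$, it normalizes $K$. By (\ref{eqn:product}), the
normalizer of $K$ contains $\G_S(d)$ and $\tau_e$. These generate $\G_S$,
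because the Humphries curves can be chosen so that they include $d$ and $e$ and
so that $e$ is the only one that crosses $d$. Thus $K$ is normal. It contains
$\tau_d$, which is the image of a boundary twist of $S_d$. The conjugates of
$\tau_d$ generate $\G_S$.
\end{proof}

\begin{lemma}
\label{lem:homology}
The conjugation action of $T_Z$ on $H_1(B;\C)$ is unipotent.
\end{lemma}

\begin{proof}
Let $p,q\in\Zbar$ be the centers of the disks that cap $S_d$. Since $\Zbar$ has
genus $\ge 2$, the Birman exact sequences give a filtration of $B$ by normal
subgroups of $\G_{S_d}$ whose successive quotients are
$$
\Z^2,\quad \pi_1(\Zbar-\{p\},q),\quad \pi_1(\Zbar,p).
$$
The first is central. The abelianization of each of the other two is
$H_1(\Zbar;\Z)$ with its natural action. So $T_Z$ acts trivially on all three
abelianizations. The result follows as $H_1$ is right exact.
\end{proof}

\begin{proposition}
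\label{prop:subtorelli}
Suppose that $\rho:\G_S\to\GL(E)$ is irreducible. If all lanterns in $S$ are
unipotent, then $T_{S_d}$ acts unipotently.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:braid}, $B$ acts unipotently. The image $A$ in
$\End E$ of the augmentation ideal of $\C[B]$ is therefore a nilpotent algebra.
The group $T_Z$ acts on it by conjugation, and $A^k/A^{k+1}$ is an equivariant
quotient of $H_1(B;\C)^{\otimes k}$. Lemma~\ref{lem:homology} implies that
$T_Z$ acts unipotently on $A$. So some term $L^mT_Z$ of its lower central
series acts trivially on $A$. That is, $\rho(L^mT_Z)$ commutes with $\rho(B)$.

It also commutes with $\rho(\tau_e)$. By Lemma~\ref{lem:generate} and Schur's
Lemma, it consists of scalars. Hence $\rho(T_Z)$ is nilpotent.

Every curve in $S$ is a boundary component of a lantern, so all Dehn twists are
unipotent. The group $T_Z$ is generated by separating twists (including the
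boundary twist) and bounding pair maps \cite{powell,putman:cut}. Thus
$\rho(T_Z)$ is generated by unipotent elements. Being nilpotent, it acts
unipotently. The result now follows from (\ref{eqn:product}).
\end{proof}

\begin{theorem}
\label{thm:main}
Suppose that $S$ is a closed surface of genus $g\ge 3$, that $L$ is a lantern
in $S$ with connected complement, and that $x$ and $y$ are curves in $L$ with
intersection number two. For a representation $\rho:\G_S\to\GL(V)$, the
following are equivalent:
\begin{enumerate}
\item[(i)] the group generated by $\tau_x$ and $\tau_y$ acts unipotently;
\item[(ii)] every composition factor of $V$ is the pullback of an algebraic
representation of $\Sp(H_1(S))$;
\item[(iii)] $\rho$ extends to an algebraic representation of $\cG_S$.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{prop:extend} shows that (ii) and (iii) are equivalent and that
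they imply (i). Assume (i). Since $S-L$ is connected, $x$ and the four boundary
circles of $L$ are non-separating. The boundary twists of $L$ are thus
conjugate to $\tau_x$, and so are unipotent. As they are central in $\G_L$, the
lantern $L$ is unipotent. By Proposition~\ref{prop:lanterns}, all lanterns are
unipotent. By Proposition~\ref{prop:extend}, it suffices to show that $T_S$
acts trivially on each composition factor $E$ of $V$.

Suppose that $d$ and $d'$ are disjoint homologous non-separating curves. Then
$d'$ separates $S_d$, so that $\tau_{d'}\in T_{S_d}$. This is a normal subgroup
of $\G_{S_d}$, and it acts unipotently on $E$ by
Proposition~\ref{prop:subtorelli}. So $d'$ is subordinate to $d$, and vice
versa. Proposition~\ref{prop:compare} gives $W^d_\bullet=W^{d'}_\bullet$.

When $g\ge 3$, any two homologous non-separating curves can be joined by a
sequence of such curves in which consecutive terms are disjoint and homologous
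\cite{putman:conn}. Therefore $W^d_\bullet$ depends only on the homology class
of $d$, and is preserved by $T_S$. By Lemma~\ref{lem:commute}, the action of
$T_S$ on $E$ commutes with every non-separating twist. It is therefore by
scalars. Since $T_S$ is generated by bounding pair maps \cite{johnson}, which
are unipotent, the action is trivial.
\end{proof}

The result extends to surfaces with boundary, and hence to surfaces with marked
points, provided that all lanterns are tested.

\begin{corollary}
If $Y$ has genus $\ge 3$, then a representation of $\G_Y$ extends to $\cG_Y$ if
and only if all lanterns in $Y$ are unipotent.
\end{corollary}

\begin{proof}
The condition is necessary by Proposition~\ref{prop:extend}. If it holds, then
Proposition~\ref{prop:braid} implies that the composition factors are
$\G_{\Ybar}$-modules. They satisfy condition (i) of Theorem~\ref{thm:main},
and so they satisfy (ii). Now apply Proposition~\ref{prop:extend}.
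\end{proof}

\begin{remark}
\label{rem:scott}
Condition (i) holds when $(\rho(\tau_x)-1)^2=0$. On a composition factor $E$ of
the restriction of $\rho$ to $\G_L$, the lantern relation gives three
generators with product $1$, each of which differs from the identity by an
operator of rank at most $\frac12\dim E$. Scott's inequality \cite{scott} says
that these ranks add up to at least $2\dim E$ unless $E$ is trivial. This
argument gives nothing when there are Jordan blocks of size three or more.
\end{remark}

\section{Characterizations of the Relative Completion}
\label{sec:applications}

We retain the notation of Theorem~\ref{thm:main}. Denote the free group
generated by $\tau_x$ and $\tau_y$ by $F$.

\subsection{Proalgebraic Completions}

Denote the proalgebraic completion of a discrete group $\Delta$ by
$\Delta^\alg$. Its algebraic representations are all of the representations of
$\Delta$. The unipotent completion $\Delta^\un$ is a quotient of it.

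\begin{corollary}
The kernel of $\G_S^\alg\to\cG_S$ is the smallest closed normal subgroup that
contains the image of $\ker\{F^\alg\to F^\un\}$.
\end{corollary}

\begin{proof}
A closed normal subgroup of a proalgebraic group is determined by the
representations on which it acts trivially. By Theorem~\ref{thm:main}, these
are the same for the two subgroups.
\end{proof}

\begin{corollary}
If $\rho(\tau_x)$ is unipotent, then either $\rho$ extends to $\cG_S$ or
$\rho(F)$ contains a non-abelian free group.
\end{corollary}

\begin{proof}
If $\rho(F)$ contains no such group, it is virtually solvable by the Tits
alternative. It is generated by unipotent elements, and so acts unipotently.
\end{proof}

\subsection{Handlebodies}

Suppose that $S$ bounds the handlebody $U$. A {\em meridian} is a curve that
bounds a disk in $U$. The twists about all meridians lie in the term $M^U_{-2}$
of Hain's filtration of $\cG_S$ \cite[\S\S8--10]{hain:rwf}. No larger quotient
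of $\G_S^\alg$ has a filtration with this property.

\begin{corollary}
A representation $\rho:\G_S\to\GL(V)$ extends to $\cG_S$ if and only if $V$ has
a finite filtration $M_\bullet$ such that
$(\rho(\tau_c)-1)M_k\subseteq M_{k-2}$ for all $k$ and all meridians $c$ of
$U$.
\end{corollary}

\begin{proof}
Such a filtration exists exactly when the group generated by the twists about
meridians acts unipotently. The classes of the meridians span an isotropic
subspace of $H_1(S)$, so this group maps into a prounipotent subgroup of
$\cG_S$. For the converse, write $U$ as a ball joined by four $1$-handles to a
handlebody of genus $g-3$. The part of $S$ that lies on the ball is a lantern
with connected complement, and all curves in it are meridians. Apply
Theorem~\ref{thm:main}.
\end{proof}

Suppose that $\gamma$ is a pants decomposition of $S$ by non-separating curves
that contains $\partial L$ and $x$. Replacing $x$ by $y$ is an $A$-move. Denote
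the resulting pants decomposition by $\gamma'$. Set
$N_\gamma=\sum_{c\in\gamma}N_c$.

\begin{corollary}
Suppose that $V$ is a semi-simple $\G_S$-module on which $\tau_x$ is unipotent.
If $W(N_\gamma)_\bullet=W(N_{\gamma'})_\bullet$, then $V$ is the pullback of an
algebraic representation of $\Sp(H_1(S))$.
\end{corollary}

\begin{proof}
The weight filtration is constant on the open cone spanned by the $N_c$ with
$c\in\gamma$ \cite[Thm.~7.1]{mochizuki:nilp}. Since $N_x$ is the difference of
two elements of this cone, it lowers $W(N_\gamma)_\bullet$ by $2$. Likewise
$N_y$ lowers $W(N_{\gamma'})_\bullet$ by $2$. So $F$ acts unipotently.
\end{proof}

\subsection{Variations of Hodge Structure}

A mixed Hodge structure is {\em Hodge--Tate} if all of its non-zero Hodge
numbers have type $(p,p)$. The limit of the first homology of the universal
curve at a rational nodal curve is an example. The next result says that every
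local system that degenerates in this way is obtained from that one.

\begin{corollary}
Suppose that $V$ underlies a polarized variation of Hodge structure over
$\M_g$, where $g\ge 3$, and that non-separating Dehn twists act unipotently. If
its limit mixed Hodge structure at one irreducible curve with $g$ nodes is
Hodge--Tate, then $V$ is the pullback of an algebraic representation of
$\Sp(H_1(S))$.
\end{corollary}

\begin{proof}
The $g$ vanishing cycles cut $S$ into a sphere $Y$ with $2g$ holes. Let $N$ be
the sum of the logarithms of their twists. By \cite{schmid,cattani-kaplan},
each $\Gr_k^{W(N)}V$, with its action of $\G'_Y$, underlies a polarizable
variation of Hodge structure over $\M_{0,2g}$. By hypothesis it has only one
Hodge type, so that its polarization is definite and its monodromy is unitary.
Choose a lantern in $Y$, three of whose boundary circles are different
vanishing cycles. Its complement in $S$ is connected, so we may take it to be
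$L$. The twists $\tau_x$ and $\tau_y$ are both unitary and unipotent on
$\Gr_k^{W(N)}V$, and therefore trivial. Thus $F$ acts unipotently on $V$. Since
$V$ is semi-simple \cite{schmid}, the result follows from
Theorem~\ref{thm:main}.
\end{proof}

\end{document}
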